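\documentclass{article}
\usepackage{amsfonts,amsmath}

\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\begin{document}

\title{On ordinary lines in complex space and $\vee$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.}
We show that $N$ points of a complex projective space, at most $3N/4$ of which lie in any one plane, span at least
$$N^2/40+N$$
lines containing exactly two of the points. This answers a question of Basit, Dvir, Saraf and Wolf. The proof measures, one two-dimensional plane at a time, how far the corresponding vectors are from forming a $\vee$-system.}

\section*{Introduction.}

Let ${\cal P}$ be a set of $N$ points in a projective space over ${\bf K}={\bf R}$ or ${\bf C}$, not all in one plane. For $m\ge 2$ let $t_m$ be the number of lines containing exactly $m$ points of ${\cal P}$. The lines with $m=2$ are called {\it ordinary}. Define $s\ge 1$ by the condition that the largest number of points of ${\cal P}$ in a plane is $N-s$.

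Planar sets are excluded because a non-collinear set in the complex plane may have no ordinary lines at all. Kelly \cite{K}, answering a question of Serre, deduced from Hirzebruch's inequality \cite{H} that outside the planar case $t_2>0$. Basit, Dvir, Saraf and Wolf \cite{BDSW} improved this to $t_2\ge 3N/2$ when $s\ge 2$. They also obtained a quadratic bound for sets which are not concentrated in a subspace of dimension three, and asked whether $t_2$ is already quadratic in $N$ for sets which are not concentrated in a plane.

Over ${\bf R}$ this was proved by de Zeeuw \cite{Z}, who combined Kelly's projection argument with Beck's theorem. Over ${\bf C}$ there are now sharp incidence inequalities in all dimensions, due to de Borbon and Panov \cite{BP1,BP2}, and related bounds for point degrees and ordinary lines due to Kroeker and Lund \cite{KL}. In dimension three, however, the best lower bound for $t_2$ that I know of is still linear in $N$.

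Here we settle the question, for all values of $s$ and with explicit constants.

\medskip

{\bf Theorem.} {\it If $s\ge N/4$, then
$$t_2\ge \frac{N^2}{40}+N \quad\mbox{for } {\bf K}={\bf C},\qquad\qquad t_2\ge \frac{N^2}{24}+N \quad\mbox{for } {\bf K}={\bf R}.$$
If $s<N/4$, then $t_2\ge s(N-2s+1)$. In particular, $t_2\ge sN/40$ in all cases.}

\medskip

Thus if no plane contains more than $cN$ of the points, with $c<1$, there are at least $(1-c)N^2/40$ ordinary lines. Examples given below show that the order $sN$ is correct and that $1/40$ cannot be replaced by any constant larger than $1/12$.

The approach has a parallel in the theory of the WDVV equations. Veselov \cite{V} splits an identity involving all pairs of vectors of a configuration into identities on the two-dimensional planes. He deduces from these that, in the irreducible case, the operator $M=\sum m_\alpha\,\alpha\otimes\alpha$ is scalar, and hence that the configuration gives a $\vee$-system. We use two similar ingredients in the opposite order: first we make $M$ almost scalar, and then we read this property plane by plane. A spatial set with few ordinary lines turns out to be close to a $\vee$-system in which almost all angles equal $\pi/3$, and a large set of vectors in a fixed dimension cannot have this property.

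\section*{Balanced configurations and the $\vee$-conditions}

The material of this section is known, and we include the proofs for completeness. The way it is arranged is close to that of de Borbon and Panov \cite{BP2}.

Let ${\cal A}$ be a set of $N$ pairwise non-proportional non-zero vectors in $V={\bf K}^r$, $r\ge 2$, representing $N$ points of the projective space. The lines spanned by these points correspond to the two-dimensional subspaces $\Pi\subset V$ containing at least two vectors of ${\cal A}$. The letter $\Pi$ will always denote such a subspace. Sums over $\alpha\ne\beta$ run over ordered pairs. Each pair lies in exactly one $\Pi$, so
\begin{equation}\label{pairs}
\sum_{m\ge 2} m(m-1)\,t_m=N^2-N.
\end{equation}

Choose a positive definite Hermitian form on $V$ (a Euclidean one if ${\bf K}={\bf R}$). Let $M_\alpha$ be the orthogonal projector onto the line ${\bf K}\alpha$, and put
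$$
M=\sum_{\alpha\in{\cal A}}M_\alpha,\qquad M_\Pi=\sum_{\alpha\in{\cal A}\cap\Pi}M_\alpha,\qquad
x_{\alpha\beta}=\tr M_\alpha M_\beta=\frac{|(\alpha,\beta)|^2}{(\alpha,\alpha)(\beta,\beta)} .
$$
Then $0\le x_{\alpha\beta}\le 1$ and $x_{\alpha\alpha}=1$. Expanding $\tr M^2$ and grouping the pairs by planes, we get
\begin{equation}\label{split}
\sum_\Pi\ \sum_{\alpha\ne\beta\in{\cal A}\cap\Pi}x_{\alpha\beta}=\tr M^2-N .
\end{equation}

If $\Pi$ contains $m$ vectors of ${\cal A}$, then $M_\Pi$ is self-adjoint, with trace $m$ and image $\Pi$. Therefore
\begin{equation}\label{local}
\sum_{\alpha\ne\beta\in{\cal A}\cap\Pi}x_{\alpha\beta}=\tr M_\Pi^2-m\ \ge\ \frac{m^2}{2}-m .
\end{equation}
Equality holds exactly when $M_\Pi$ is scalar on $\Pi$, or equivalently when
$$[M_\Pi,M_\alpha]=0\quad\mbox{for all }\alpha\in{\cal A}\cap\Pi .$$
These commutation relations are the Hermitian version of the $\vee$-conditions for vectors of equal length (see \cite{V,BPV}).

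The right hand side of (\ref{split}) is smallest when $M$ is scalar, because
\begin{equation}\label{trace}
\tr M^2=\frac{N^2}{r}+\tr X^2,\qquad X=M-\frac Nr\,I .
\end{equation}
Call ${\cal A}$ {\it balanced} if every subspace $U\subset V$ contains at most $(N/r)\dim U$ of its vectors. For balanced configurations one can make $X$ as small as one likes (cf. Barthe \cite{B}).

\medskip

{\bf Proposition 1.} {\it If ${\cal A}$ is balanced, then for every $\varepsilon>0$ there is a positive definite form on $V$ for which}
$$\tr M^2\le \frac{N^2}{r}+\varepsilon .$$

To prove this, fix the standard form and consider the function
$$\Phi(g)=\sum_{\alpha\in{\cal A}}\log|g\alpha|^2,\qquad g\in SL_r({\bf K}).$$
We use Edmonds' description of the base polytope \cite[Corollary 40.2d]{S}. It says that a function $w\ge0$ on ${\cal A}$ is a convex combination of the indicator functions of bases $B\subset{\cal A}$ of $V$, provided that its total sum is $r$ and that $\sum_{\alpha\in{\cal A}\cap U}w(\alpha)\le\dim U$ for all subspaces $U$. The constant function $r/N$ satisfies these conditions. If $\lambda_B$ are the corresponding coefficients, then Hadamard's inequality gives
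$$
\frac rN\,\Phi(g)=\sum_B\lambda_B\sum_{\alpha\in B}\log|g\alpha|^2\ \ge\ \sum_B\lambda_B\log|\det B|^2 .
$$
So $\Phi$ is bounded below, and we can choose $g$ with $\Phi(g)\le\inf\Phi+\varepsilon/(2N)$.

Let $u_\alpha=g\alpha/|g\alpha|$, and let $X$ be the operator (\ref{trace}) for these vectors. It is self-adjoint and traceless, so $e^{-\tau X/2}\in SL_r({\bf K})$ for real $\tau$. Consider
$$f(\tau)=\Phi(e^{-\tau X/2}g)-\Phi(g)=\sum_{\alpha}\log(e^{-\tau X}u_\alpha,u_\alpha).$$
We have $f(0)=0$ and $f'(0)=-\tr XM=-\tr X^2$. The second derivative of each summand is the variance of a probability distribution on the eigenvalues of $X$, so $f''\le N\tr X^2$. Hence
$$-\frac{\varepsilon}{2N}\le f(1/N)\le-\frac{\tr X^2}{2N}.$$
Thus $\tr X^2\le\varepsilon$, and the form $(gu,gv)$ has the required property.

\medskip

{\bf Remark.} For a balanced configuration in ${\bf K}^4$, the relations (\ref{pairs})--(\ref{local}) and Proposition 1 give
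\begin{equation}\label{linear}
2t_2\ge 3N+\sum_{m\ge4}m(m-3)\,t_m .
\end{equation}
This is the three-dimensional case of the inequality of \cite{BP1,BP2}. It says nothing quadratic about $t_2$ when almost all lines have three points, and this is the situation we have to exclude.

\section*{Main Inequality and proof of the Theorem.}

For $m=3$, equality in (\ref{local}) forces all three numbers $x_{\alpha\beta}$ to equal $1/4$, as in the root system $A_2$. We need a stable version of this fact. Put
$$\varphi(x)=13x-4x^2=3+11\left(x-\tfrac14\right)-4\left(x-\tfrac14\right)^2 ,$$
and note that $\varphi(x)\ge 9x\ge0$ on $[0,1]$.

\medskip

{\bf Lemma 1.} {\it Any three non-zero vectors $\alpha,\beta,\gamma$ in a two-dimensional subspace satisfy}
$$\varphi(x_{\alpha\beta})+\varphi(x_{\beta\gamma})+\varphi(x_{\gamma\alpha})\ge 9 .$$

Write $x,y,z$ for the three arguments, and let $\sigma=x+y+z$ and $e=xy+yz+zx$. If $\sigma\ge1$, the claim follows from $\varphi(x)\ge9x$. So assume that $\sigma<1$. The computation (\ref{local}) with $m=3$ gives $\sigma\ge3/4$.

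Normalise the vectors to unit length. Their Gram determinant vanishes:
$$1-\sigma+2\,{\rm Re}\,\big[(\alpha,\beta)(\beta,\gamma)(\gamma,\alpha)\big]=0 .$$
Therefore $(1-\sigma)^2\le4xyz$. Combining this with the elementary inequality $e^2\ge3\sigma xyz$, we find
$$e\ \ge\ \frac{\sqrt{3\sigma}}{2}\,(1-\sigma)\ \ge\ \frac34\,(1-\sigma).$$
Since $x^2+y^2+z^2=\sigma^2-2e$ and $9-4\sigma\le6$, it follows that
$$\varphi(x)+\varphi(y)+\varphi(z)-9=8e-(1-\sigma)(9-4\sigma)\ \ge\ 0,$$
as claimed.

\medskip

{\bf Lemma 2.} {\it If $\Pi$ contains $m\ge3$ vectors of ${\cal A}$, then}
$$\sum_{\alpha\ne\beta\in{\cal A}\cap\Pi}\varphi(x_{\alpha\beta})\ge3m(m-1).$$

Indeed, add up the inequalities of Lemma 1 over all $\binom m3$ triples in ${\cal A}\cap\Pi$. Each unordered pair occurs in $m-2$ triples, so the sum over unordered pairs is at least $9\binom m3/(m-2)=\frac32m(m-1)$. The sum over ordered pairs is twice as large.

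\medskip

The last ingredient is the classical inequality of Welch and Sidelnikov \cite{W,Si}. Let $c_r$ be the mean value of $|v_1|^4$ on the unit sphere of ${\bf K}^r$:
$$c_r=\frac{2}{r(r+1)}\quad\mbox{for }{\bf K}={\bf C},\qquad\qquad c_r=\frac{3}{r(r+2)}\quad\mbox{for }{\bf K}={\bf R}.$$

{\bf Lemma 3.} {\it For any positive definite form on $V$,}
$$\sum_{\alpha,\beta\in{\cal A}}x_{\alpha\beta}^2\ge c_rN^2 .$$

To see this, equip the real space of self-adjoint operators with the scalar product $\tr AB$. In its tensor square consider
$$T=\sum_{\alpha\in{\cal A}}M_\alpha\otimes M_\alpha,\qquad T_0=\int M_v\otimes M_v\,dv,$$
where $dv$ is the invariant probability measure on the unit sphere. By invariance, $(M_u\otimes M_u,T_0)=c_r$ for every $u\ne0$. So $(T,T_0)=Nc_r$ and $(T_0,T_0)=c_r$, while $(T,T)=\sum x_{\alpha\beta}^2$. The Lemma is the Cauchy--Schwarz inequality for $T$ and $T_0$.

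\medskip

{\bf Proposition 2.} {\it Every balanced configuration of $N$ vectors in ${\bf K}^r$ satisfies the Main Inequality}
\begin{equation}\label{main}
t_2\ \ge\ \frac16\left(3-\frac{13}{r}+4c_r\right)N^2+N .
\end{equation}

Take the form provided by Proposition 1, and estimate the sum
$$S=\sum_{\alpha\ne\beta}\varphi(x_{\alpha\beta})$$
in two ways. First split it over the planes $\Pi$. The planes containing two vectors contribute a non-negative amount, so Lemma 2 and (\ref{pairs}) give
$$S\ \ge\ 3\sum_{m\ge3}m(m-1)\,t_m=3\,(N^2-N-2t_2).$$
On the other hand, (\ref{split}), Proposition 1 and Lemma 3 give
$$S=13\,(\tr M^2-N)-4\Big(\sum_{\alpha,\beta}x_{\alpha\beta}^2-N\Big)\ \le\ \Big(\frac{13}{r}-4c_r\Big)N^2-9N+13\varepsilon .$$
The number $t_2$ does not depend on the form. Comparing the two estimates and letting $\varepsilon\to0$, we obtain (\ref{main}).

\medskip

For $r=4$ we have $c_4=1/10$ over ${\bf C}$ and $c_4=1/8$ over ${\bf R}$. The coefficient of $N^2$ in (\ref{main}) is then $1/40$ and $1/24$ respectively.

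\medskip

{\bf Remark.} The reason for the quadratic bound is now visible. If $t_2$ were $o(N^2)$, the mean value $1/4$ of the numbers $x_{\alpha\beta}$ would force almost all of them to be close to $1/4$. Their mean square would then be close to $1/16$, whereas by Lemma 3 it is at least $1/10$.

\medskip

We now prove the Theorem. Represent ${\cal P}$ by vectors and apply a generic linear map to ${\bf K}^4$, chosen to be injective on the span of any four of the vectors. Such a map preserves both the collinearity and the coplanarity of subsets of ${\cal P}$, in both directions. So it does not change $N$, $s$ or $t_2$, and we may assume that ${\cal P}$ spans the three-dimensional projective space. In particular $N\ge4$. There are three cases.

\smallskip

{\it Case 1: $s<N/4$.} Take a plane containing $N-s$ points of ${\cal P}$, and a point $q\in{\cal P}$ outside it. The $N-s$ lines joining $q$ to these points are distinct, and each meets the plane only once. At most $s-1$ of them contain a further point of ${\cal P}$. Hence at least $N-2s+1$ of them are ordinary. Different points $q$ give different ordinary lines, so
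$$t_2\ge s(N-2s+1)>sN/2 .$$

{\it Case 2: $s\ge N/4$, and no line contains more than $N/2$ points.} The corresponding vectors form a balanced configuration in ${\bf K}^4$, and Proposition 2 gives the result.

\smallskip

{\it Case 3: $s\ge N/4$, and some line $\ell$ contains more than $N/2$ points.} Let $k<N/2$ be the number of points of ${\cal P}$ outside $\ell$. A plane through $\ell$ contains at most $(N-s)-(N-k)=k-s$ of them. Some such plane contains at least one, so $k\ge s+1$.

Let $q$ be one of these $k$ points. The $N-k$ lines joining $q$ to ${\cal P}\cap\ell$ lie in the plane spanned by $q$ and $\ell$, so at most $k-s-1$ of them contain a third point. The number of ordinary lines among them is therefore at least $N-2k+s+1\ge s+2$. Again different points $q$ give different ordinary lines, so
$$t_2\ \ge\ (s+1)(s+2)\ \ge\ \frac{N^2}{16}+\frac{3N}{4}+2\ >\ \frac{N^2}{24}+N .$$
The last inequality holds because $N^2/48-N/4+2$ has negative discriminant.

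\smallskip

In Cases 2 and 3 we have $t_2\ge N^2/40\ge sN/40$. This completes the proof of the Theorem.

\medskip

A set is called a $\delta$-Sylvester--Gallai configuration if each of its points is joined to at least $\delta(N-1)$ of the others by non-ordinary lines. The methods of design matrices and operator scaling \cite{DSW,DGOS} bound the dimension of such a set in terms of $\delta$, but those bounds give planarity only for $\delta=1$. The Theorem shows that Kelly's conclusion survives a fixed proportion of exceptions.

\medskip

{\bf Corollary.} {\it Every complex $\delta$-Sylvester--Gallai configuration with $\delta\ge19/20$ lies in a plane.}

\medskip

Indeed, each point of such a set lies on at most $(N-1)/20$ ordinary lines, so $t_2<N^2/40$. If the set were not planar, the Theorem would give $s<N/4$. But then the point $q$ of Case 1 would lie on more than $N/2$ ordinary lines, which is a contradiction.

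\medskip

For examples we turn to the mirrors of reflection groups (cf. \cite{KL}). For $k\ge3$ consider the configuration
$$G(k,k,r)=\{\,e_i-\zeta e_j:\ \ 1\le i<j\le r,\ \ \zeta^k=1\,\}.$$
Two of its points span an ordinary line exactly when their supports are disjoint.

For $r=3$ there are no ordinary lines. Adding $s\le k$ points outside the plane creates at most $sN$ of them. So the order $sN$ in the Theorem is correct.

For $r=4$ we have $N=6k$, $s=N/2$ and $t_2=3k^2=N^2/12$. So the constant $1/40$ cannot be raised above $1/12$, and the constant $19/20$ in the Corollary cannot be lowered below $5/6$. For $k=3$ the Theorem gives $t_2\ge26.1$, and the actual value is $27$.

The Main Inequality becomes an equality for the following root systems, the last two of which belong to the Shephard--Todd groups:
$$
\begin{array}{c|cccc|cc}
 & D_4 & E_6 & E_7 & E_8 & G_{33} & G_{34}\\ \hline
{\bf K} & {\bf R} & {\bf R} & {\bf R} & {\bf R} & {\bf C} & {\bf C}\\
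r & 4 & 6 & 7 & 8 & 5 & 6\\
N & 12 & 36 & 63 & 120 & 45 & 126\\
t_2 & 18 & 270 & 945 & 3780 & 270 & 2835
\end{array}
$$
In each case $M$ is scalar by Schur's lemma, which implies that the configuration is balanced. All $x_{\alpha\beta}$ with $\alpha\ne\beta$ equal $0$ or $1/4$, and the ordinary lines correspond to the orthogonal pairs. So $t_2$ can be read off from (\ref{split}). In particular, the real bound in the Theorem is attained by $D_4$.

\section*{Concluding remarks.}

The argument also gives an improvement in every higher dimension. For a balanced configuration in ${\bf C}^r$, the relations (\ref{split}) and (\ref{local}) yield
$$t_2\ge\left(\frac12-\frac2r\right)N^2+\frac{3N}{2}.$$
For $r=5$ and $r=6$ the Main Inequality raises the leading coefficient from $1/10$ to $1/9$ and from $1/6$ to $43/252$.

For arbitrary $r$, divide ${\bf CP}^{r-1}$ into finitely many pieces, say $q_r$, such that any two points of the same piece have $x_{\alpha\beta}\ge1/2$. At least $N^2/q_r-N$ ordered pairs of distinct points then lie in a common piece. Lemma 2 can be rewritten as
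$$\sum\left(x_{\alpha\beta}-\tfrac14\right)\ge\tfrac4{11}\sum\left(x_{\alpha\beta}-\tfrac14\right)^2,$$
where both sums run over the pairs on a non-ordinary line. A pair in a common piece contributes at least $1/44$ to the right hand side if its line is non-ordinary, and at least $1/2$ to the sum (\ref{split}) if its line is ordinary. Hence
$$\tr M^2-N\ \ge\ \frac14\,(N^2-N-2t_2)+\frac1{44}\left(\frac{N^2}{q_r}-N\right),$$
and Proposition 1 gives
$$t_2\ \ge\ \left(\frac12-\frac2r+\frac1{22\,q_r}\right)N^2 .$$
So the coefficient $\frac12-\frac2r$ is not asymptotically optimal for any $r\ge4$.

We have not determined the best asymptotic constant in complex three-space, which lies between $1/40$ and $1/12$. It is natural to ask whether the configurations $G(k,k,4)$ are extremal for large $N$. Lemma 3 is not sharp for them, so a proof of this would need an additional idea.

\end{document}
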